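# The sharp Mihlin–Hörmander threshold for Fourier multipliers on graded Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fischer and Ruzhansky proved a multiplier theorem for operator-valued symbols of smoothness $s>Q/2$ on a graded group $G$. We prove a theorem that contains theirs and has the optimal threshold $\varsigma(G)$ when smoothness is measured in operator norm. We determine exactly which graded groups have $\varsigma(G)<Q/2$. Every stratified group of step at least three has $\varsigma(G)\le (Q-1)/2$, and this bound is attained. It follows that the Christ–Mauceri–Meda threshold $Q/2$ for sub-Laplacians is not sharp on any non-abelian stratified group.

## 1. Introduction

### Notation

Let $G$ be a graded group of dimension $n$ and homogeneous dimension $Q$. We identify it with $\mathfrak g=\bigoplus\mathfrak g_j$ by the exponential map. Fix a homogeneous basis $X_1,\dots,X_n$, with weights $\upsilon_l$, part of which spans the centre $\mathfrak z$.

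Write $x_l$ for the coordinates of $x$, $x_{(j)}$ for its component in $\mathfrak g_j$, and $\|x\|$ for its Euclidean norm. Put $|x|=\max|x_l|^{1/\upsilon_l}$ and $B_R=\{|x|\le R\}$. Degrees of polynomials on $G$ refer to the dilations $D_r$, and $u_r=r^{-Q}u\circ D_{1/r}$. An element $Y\in\mathfrak g$ acts as a left-invariant vector field, and $\tilde Y$ is the right-invariant one.

As in [FR], a symbol $\sigma=\widehat\kappa\in L^\infty(\widehat G)$ defines $T_\sigma h=h*\kappa$, and $\Delta^\alpha\sigma=\widehat{x^\alpha\kappa}$. Put $\|u\|_{(q)}=\|\widehat u\|_{L^q(\widehat G)}$, using Schatten norms and Plancherel measure. Then $\|u\|_{(2)}=\|u\|_2$, and $\|u\|_{\rm op}:=\|u\|_{(\infty)}$ is the norm on $L^2$ of convolution by $u$ on either side.

Let $\mathcal R$ be a positive Rockland operator of degree $\nu$, and let $K_F$ be the kernel of $F(\mathcal R)$. By Hulanicki's theorem, $F\mapsto K_F$ is continuous from $\mathcal S(\mathbb R)$ to $\mathcal S(G)$. Fix a smooth $\chi$ on $[0,\infty)$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Put $\eta(\lambda)=\chi(\lambda)-\chi(2^\nu\lambda)$, and fix $\zeta\in C_c^\infty(0,\infty)$ with $\zeta\eta=\eta$.

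Let $\psi_0\in C_c^\infty(B_2)$ equal $1$ on $B_1$, and put $\psi_k=\psi_0\circ D_{2^{-k}}-\psi_0\circ D_{2^{1-k}}$ for $k\ge1$. Define
$$
\|\sigma\|^{\rm r}_{s,q}=\sup_{r>0,\,k\ge0}2^{ks}\|\psi_k\,(K_\eta*\kappa_r)\|_{(q)},\qquad
\|\sigma\|^{\rm l}_{s,q}=\sup_{r>0,\,k\ge0}2^{ks}\|\psi_k\,(\kappa_r*K_\eta)\|_{(q)},
$$
and let $\|\sigma\|_{s,q}$ be their sum. On $\mathbb R^n$ this is the usual scale-invariant $B^s_{q,\infty}$ condition. For $q=2$ the two norms are dominated by the norms of $H^s_{l.u.,R}$ and $H^s_{l.u.,L}$ in [FR].

The Mihlin condition of [FR] is
$$
\pi(\mathcal R)^{[\alpha]/\nu}\Delta^\alpha\sigma,\quad \Delta^\alpha\sigma\,\pi(\mathcal R)^{[\alpha]/\nu}\in L^\infty(\widehat G)\qquad\text{for }[\alpha]=\textstyle\sum\upsilon_l\alpha_l\le N.\tag{M$_N$}
$$

### Known results

Fischer and Ruzhansky [FR] prove $L^p$-boundedness, $1<p<\infty$, for $\sigma\in H^s_{l.u.,R}\cap H^s_{l.u.,L}$ with $s>Q/2$. They deduce it under (M$_N$) when $N>Q/2$ is divisible by all the weights. There are extensions to Hardy spaces [HHR] and Triebel–Lizorkin spaces [CR]. For Heisenberg groups see [DM, L, B].

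To my knowledge, no such theorem with order below $Q/2$ was known for general operator-valued symbols. Hong, Hu and Ruzhansky [HHR, §1] ask whether $Q$ can be replaced by $n$ in their Hardy space theorem.

More is known for the special multipliers $F(\mathcal L)$, where $\mathcal L$ is a sub-Laplacian.

- The condition $s>Q/2$ always suffices [C, MaMe].
- The condition $s>n/2$ suffices on Heisenberg-type and Métivier groups [H, MS, HZ, M], among other two-step groups. Han and Yang [HY] recently proved this for the Engel group.
- On every two-step group the threshold lies in $[n/2,Q/2)$ [MM].
- In higher step, Martini [M] lowers $Q/2$ under an additional algebraic hypothesis. The best general bound has remained $Q/2$; see the account in [HY, §1].

### New results

Let $\varsigma=\varsigma(G)$ be the infimum of all $a$ such that, for all $f,g\in\mathcal S(G)$,
$$
\|f*u*g\|_{L^1(B_R)}\le C_{f,g}\,R^a\|u\|_{\rm op}\qquad(R\ge2).\tag{1.1}
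$$
This number does not depend on $\mathcal R$. By Cauchy–Schwarz, $\varsigma\le Q/2$.

**Theorem A.** *Let $\sigma\in L^\infty(\widehat G)$.*

1. *Let $2\le q\le\infty$ and $s>\varsigma+(Q-2\varsigma)/q$. If $\|\sigma\|_{s,q}<\infty$, then $T_\sigma$ and $T_\sigma^*$ are of weak type $(1,1)$ and bounded on $L^p$ for $1<p<\infty$, with norms $\lesssim\|\sigma\|_{s,q}$.*
2. *For $q=2$, either one of $\|\sigma\|^{\rm r}_{s,2}$ and $\|\sigma\|^{\rm l}_{s,2}$ can replace their sum in part 1.*
3. *If $1<p<\infty$ and $s>2\varsigma|1/p-1/2|$, then $\|T_\sigma\|_{p\to p}\lesssim\|\sigma\|_{s,\infty}$.*
4. *Condition (M$_N$) implies the boundedness in part 1 whenever $\min_l\upsilon_l\lfloor N/\upsilon_l\rfloor>\varsigma$.*
5. *The threshold $\varsigma$ is sharp. If $1<p\le2$ and $0<s<\varsigma-Q/p'$, some bounded symbol with $\|\sigma\|_{s,\infty}<\infty$ is not an $L^p$ multiplier. The same is true for (M$_N$) if $N<\varsigma-Q/p'$.*

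The case $q=2$ of part 1 gives the main theorem of [FR], and part 2 removes one of its two hypotheses. For $q>2$ the required order is below $Q/2$ exactly when $\varsigma<Q/2$. The next theorem, which is the core of the paper, says when this happens.

Let $\mathfrak g(\xi)=\{x:\xi([x,\mathfrak g])=0\}$. Call $\xi\in\mathfrak g^*$ *regular* if $\dim\mathfrak g(\xi)$ is minimal.

**Theorem B.**

1. *If $G$ is stratified of step at least three, then $\varsigma\le(Q-1)/2$.*
2. *A graded group has $\varsigma=Q/2$ if and only if both of the following hold:*
   - *(E1) $[\mathfrak g_i,\mathfrak g_j]=0$ whenever $i\ne j$ (this forces step at most two);*
   - *(E2) the union of the $\mathfrak g(\xi)$ over regular $\xi$ has non-empty interior in $\mathfrak g$.*
3. *The following values are exact.*

| Stratified group | $\varsigma$ |
|---|---|
| Métivier groups, including Heisenberg groups | $n/2$ |
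| Model filiform groups with $n\ge4$, including the Engel group | $(Q-2)/2$ |
| The Cartan group | $(Q-1)/2$ |
| Free two-step groups on an odd number of generators | $Q/2$ |

For example, (M$_2$) suffices on $\mathbb H^1$, where [FR] needs (M$_4$).

On the free two-step group with three generators, $n=6$ and $Q=9$. There (M$_4$) does not imply $L^p$-boundedness for $p$ near $1$. By interpolation it does not imply $H^1\to L^1$ boundedness, so the question in [HHR] has a negative answer.

**Theorem C.** *Let $\mathcal R$ be any positive Rockland operator and let $s>\varsigma(G)$. For bounded Borel $F$, the weak type $(1,1)$ norm and the $L^p$ norms, $1<p<\infty$, of $F(\mathcal R)$ are $\lesssim\sup_{t>0}\|\eta F(t\,\cdot)\|_{H^s(\mathbb R)}$. In particular, $s>(Q-1)/2$ suffices on every stratified group of step at least three.*

Together with the two-step result of [MM], this shows that **the threshold $Q/2$ for sub-Laplacians is not sharp on any non-abelian stratified group**.

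We do not treat the endpoint $s=\varsigma$. Nor do we settle whether $n/2$ is always the threshold for spectral multipliers. The Fourier and spectral thresholds can differ: on the Engel group they are $5/2$ and, by [HY], $2$.

The use of $Y-\tilde Y$ to produce weights comes from [HZ, M]. There one needs a pointwise lower bound for a bracket by a product of a function of $x$ and a function of the central frequency. Our main new step combines two different bracket relations through Lemma 2.2.

We use Grothendieck's theorem in two standard forms [P]. Let $\Sigma$ be compact and let $S:C(\Sigma)\to L^1$ be bounded. Then, for some probability measure $\omega$ on $\Sigma$,
$$
\|Sm\|_1\le C\|S\|\,\|m\|_{L^2(\omega)},\qquad
\Big\|\big(\textstyle\sum|Sm_i|^2\big)^{1/2}\Big\|_1\le C\|S\|\,\Big\|\big(\sum|m_i|^2\big)^{1/2}\Big\|_\infty,\tag{1.2}
$$
with $C$ absolute.

## 2. Upper bounds for $\varsigma$

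### 2.1. A weighted Plancherel principle

Let $\mathfrak v$ be the span of the non-central basis vectors, and put $\mathfrak v_j=\mathfrak v\cap\mathfrak g_j$. Write $x=(x',z)\in\mathfrak v\oplus\mathfrak z$. For $\mu\in\mathfrak z^*$ put $h^\mu(x')=\int h(x',z)e^{-i\mu(z)}dz$ and $\langle\mu\rangle=1+\|\mu\|$.

In this section $w=f*u*g$, with $f,g\in\mathcal S$ and $\|u\|_{\rm op}\le1$. Constants may depend on $f$ and $g$, but not on $u$, $R$ or $\mu$.

Fourier multipliers in $z$ commute with convolutions. Hence
$$\int_E\|w^\mu\|_2^2\,d\mu\le\|g\|_1^2\int_E\|f^\mu\|_2^2\,d\mu$$
for every Borel set $E$. Moreover $Yw=f*u*Yg$ and $\tilde Yw=\tilde Yf*u*g$. So for every product $A$ of left- and right-invariant vector fields and every $N$,
$$
\|(Aw)^\mu\|_{L^2(\mathfrak v)}\le C_{A,N}\langle\mu\rangle^{-N}\quad\text{for a.e. }\mu.\tag{2.1}
$$

Consider scalar or vector functions $\Psi_R(y,\mu)$, defined for $y\in\mathfrak v\cap B_1$. We write $\Psi_R=\mathcal O(R^d)$ if, for every $w$ as above, every $N$ and a.e. $\mu$,
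$$
\int_{|x'|\le R}\|\Psi_R(D_{1/R}x',\mu)\|^2\,|w^\mu(x')|^2\,dx'\le C_NR^{2d}\langle\mu\rangle^{-N}.
$$
This property is preserved by sums, pointwise domination and multiplication by powers of $\langle\mu\rangle$. By (2.1), $1=\mathcal O(1)$. More generally, (2.1) gives the following rule.

**(★)** Let $\Psi(x',\mu)$ be a polynomial. Suppose that $\Psi(x',-i\partial_z)$ is a finite sum $\sum p_\iota(x')A_\iota$, where the $p_\iota$ are polynomials of degree at most $d$ and the $A_\iota$ are as in (2.1). Then $\Psi(D_Ry,\mu)=\mathcal O(R^d)$.

**Lemma 2.1.** *Suppose that $|\Phi(y)|\le\gamma_R(\mu)\|\Psi_R(y,\mu)\|$ for $y\in\mathfrak v\cap B_1$ and a.e. $\mu$, where $\Psi_R=\mathcal O(R^{-d})$. Suppose also that, for some $0<\theta\le2$ and some $N$,*
$$
\int_{\mathfrak v\cap B_1}|\Phi|^{-\theta}<\infty,\qquad\int\gamma_R^\theta\,\langle\mu\rangle^{-N}d\mu\lesssim\log R .
$$
*Then $\varsigma\le(Q-d\theta)/2$.*

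*Proof.* Hölder's inequality for the measure $|w^\mu|^2dx'$ gives
$$
\int_{|x'|\le R}|\Phi(D_{1/R}x')|^\theta|w^\mu|^2dx'\lesssim\gamma_R(\mu)^\theta R^{-d\theta}\langle\mu\rangle^{-N}.
$$
Integrate in $\mu$ and use Plancherel's theorem in $z$. Cauchy–Schwarz then gives
$$
\|w\|_{L^1(B_R)}^2\lesssim R^{-d\theta}\log R\int_{B_R}|\Phi(D_{1/R}x')|^{-\theta}dx\lesssim R^{Q-d\theta}\log R.\qquad\square
$$

### 2.2. Two facts about matrices

In a linear space of matrices, every member maps the kernel of a member of maximal rank into the range of that member. The next lemma is a quantitative form of this classical fact.

**Lemma 2.2.** *Let $M(t)=A+tB$ be a real matrix with at most $n$ rows, where $\|B\|\le C_0$. Put*
$$
\gamma_R(t)=\sup_{\|a\|,\|b\|\le n}\frac{|a^TBb|}{R^{-1}+\|M(t)^Ta\|+\|M(t)b\|}.
$$
*Then $|\{t\in\mathbb R:\gamma_R(t)>\lambda\}|\le C\lambda^{-1}\log R$ for $\lambda\ge1$, where $C=C(n,C_0)$. Hence $\int_I\gamma_R^\theta\lesssim\log R$ for $0<\theta<1$, uniformly in $A$ and in unit intervals $I$.*

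*Proof.* Let $S_\delta$ be the set of $t$ for which some pair $a,b$ makes the quotient exceed $\lambda$ with denominator in $[\delta/2,\delta]$. Such a denominator lies between $R^{-1}$ and $n^2C_0$. So $\{\gamma_R>\lambda\}$ is covered by $O(\log R)$ sets $S_\delta$.

Suppose that $t_0,\dots,t_n\in S_\delta$ have mutual distances at least $4n^2/\lambda$. Let $a_k,b_k$ be the corresponding vectors. Then $|a_k^TBb_k|>\lambda\delta/2$. For $k\ne l$, the identity
$$
(t_k-t_l)\,a_k^TBb_l=a_k^TM(t_k)b_l-a_k^TM(t_l)b_l
$$
gives $|a_k^TBb_l|\le\lambda\delta/(2n)$.

The $(n+1)\times(n+1)$ matrix $(a_k^TBb_l)$ is therefore strictly diagonally dominant, and hence invertible. But its rank is at most $n$, a contradiction. Thus $S_\delta$ is covered by $n$ intervals of length $8n^2/\lambda$. $\square$

For the second fact, let $L_\mu$ be a matrix depending linearly on $\mu$. Let $\|L_\mu^+\|$ be the reciprocal of its least non-zero singular value, or $0$ if $L_\mu=0$. Then
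$$
\operatorname{dist}(b,\ker L_\mu)\le\|L_\mu^+\|\,\|L_\mu b\|,\qquad\int\|L_\mu^+\|^\theta\langle\mu\rangle^{-N}d\mu<\infty\tag{2.2}
$$
for small $\theta>0$ and large $N$. Indeed, let $h\not\equiv0$ be a minor of maximal size $k$. Then $\|L_\mu^+\|\lesssim\|\mu\|^{k-1}/|h(\mu)|$. The polynomial $h$ is homogeneous, and a small negative power of any non-zero polynomial is locally integrable.

### 2.3. When (E1) fails

Choose $i<j$ with $[\mathfrak g_i,\mathfrak g_j]\ne0$ and with $m=i+j$ maximal.

For $c\ge m$, the space $[\mathfrak g,\mathfrak g]\cap\mathfrak g_c$ is central. Indeed, by maximality $\mathfrak g_c$ commutes with every other layer. By the Jacobi identity it then also commutes with brackets of elements of lower layers.

Put $V_Y=Y-\tilde Y$, which vanishes when $Y$ is central. In the left-invariant frame, $V_Y$ at $x$ is the vector $(1-e^{-\operatorname{ad}x})Y$. Therefore
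$$
\sum_l[x,Y]_l\,X_l=\sum_lW_l(x)\,V_{X_l},\qquad W(x)=\frac{\operatorname{ad}x}{1-e^{-\operatorname{ad}x}}\,Y.\tag{2.3}
$$

Let $Y\in\mathfrak g_c$ with $c\in\{i,j\}$. Both $[x,Y]_l$ and $W_l(x)$ are polynomials in $x'$, homogeneous of degree $\upsilon_l-c$. The part of $W(x)$ of weight at least $m$ lies in $[\mathfrak g,\mathfrak g]$. It is therefore central and contributes nothing to (2.3).

Hence the part of $[x,Y]$ of weight at least $m$, which is also central, acts as an operator of the form in (★) with $d=m-1-c$. By maximality of $m$, this part is $[x_{(j)},Y]$ if $c=i$, and $[x_{(i)}+x_{(j)},Y]$ if $c=j$.

Write $a=y_{(i)}$ and $b=y_{(j)}$. Define matrices $M_\mu$ and $L_\mu$ by
$$
a^TM_\mu b=\mu([a,b]),\qquad b'^TL_\mu b=\mu([b,b'])\qquad(a\in\mathfrak v_i,\ b,b'\in\mathfrak v_j).
$$
After division by $R^j$ and $R^i$ respectively, (★) gives
$$
M_\mu b=\mathcal O(R^{-1}),\qquad M_\mu^Ta+R^{j-i}L_\mu b=\mathcal O(R^{-1}).\tag{2.4}
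$$

Choose a unit vector $\ell\in\mathfrak z^*$ that vanishes in all weights other than $m$ and does not vanish on $[\mathfrak g_i,\mathfrak g_j]$. Put $\Phi(y)=a^TM_\ell b$. This is a non-zero bilinear form in the independent variables $a$ and $b$. Integrating first in $a$ and then in $b$ shows that $|\Phi|^{-\theta}$ is locally integrable for every $\theta<1$.

**Proof of Theorem B(1).** Here $m\ge3$ is the step, and we take $(i,j)=(1,m-1)$. Since $2j>m$, we have $L_\mu=0$. By (2.4),
$$
\Psi_R:=R^{-1}+\|M_\mu^Ta\|+\|M_\mu b\|=\mathcal O(R^{-1}).
$$
On each line parallel to $\ell$, apply Lemma 2.2 to $M_{\mu+t\ell}=M_\mu+tM_\ell$. This gives $|\Phi|\le\gamma_R(\mu)\Psi_R$. By Fubini's theorem, $\gamma_R$ satisfies the hypothesis of Lemma 2.1 for every $\theta<1$. Hence $\varsigma\le(Q-\theta)/2$, and we let $\theta\to1$. $\square$

**General gradings.** Let $\Pi_\mu$ be the orthogonal projection onto $\ker L_\mu$. Since $L_\mu$ is skew, $\Pi_\mu L_\mu=0$. Also $M_\mu^Ta=\mathcal O(1)$ and $j-i\ge1$. So (2.4) gives
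$$
\Psi_R:=R^{-1}+\|M_\mu b\|+\|L_\mu b\|+\|(M_\mu\Pi_\mu)^Ta\|=\mathcal O(R^{-1}).
$$
Because $2j\ne m$, the projection $\Pi_\mu$ is constant on lines parallel to $\ell$. Lemma 2.2 therefore applies to $M_\mu\Pi_\mu+tM_\ell\Pi_\mu$. Call the resulting function $\gamma_R^0(\mu)$.

Using $\|b-\Pi_\mu b\|\le\|L_\mu^+\|\Psi_R$, we obtain
$$
|\Phi(y)|\lesssim\big(1+\gamma_R^0(\mu)\big)\big(1+\langle\mu\rangle\|L_\mu^+\|\big)\Psi_R.
$$
By (2.2) and Cauchy–Schwarz, Lemma 2.1 applies for small $\theta>0$. Thus $\varsigma<Q/2$ whenever (E1) fails.

### 2.4. When (E1) holds

The Jacobi argument above now gives $[\mathfrak g,\mathfrak g]\subset\mathfrak z$. Define $J_\mu$ on $\mathfrak v$ by $\langle J_\mu y,Y\rangle=\mu([y,Y])$. It preserves each $\mathfrak v_j$. For $\mu=\xi|_{\mathfrak z}$ we have $\mathfrak g(\xi)=\ker J_\mu\oplus\mathfrak z$.

The field $V_Y$ acts on $w^\mu$ as multiplication by $i\langle J_\mu x',Y\rangle$. Applying (★) to products of $d$ such fields gives
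$$
\|J_\mu y\|^d=\mathcal O(R^{-d})\qquad(d\in\mathbb N).\tag{2.5}
$$

Suppose that (E2) fails. The union of the spaces $\ker J_\mu$, over those $\mu$ for which $J_\mu$ has maximal rank, is then a semialgebraic set with empty interior. So some non-zero polynomial $\Phi$ vanishes on it. For $|y|\le1$ and a.e. $\mu$,
$$
|\Phi(y)|\lesssim\operatorname{dist}(y,\ker J_\mu)\le\|J_\mu^+\|\,\|J_\mu y\|.
$$
By (2.2), (2.5) and Lemma 2.1, $\varsigma<Q/2$. This completes the "only if" part of Theorem B(2).

### 2.5. Métivier and filiform groups

On a Métivier group, $\mathfrak z=\mathfrak g_2$ and $\|J_\mu y\|\gtrsim\|\mu\|\|y\|$. This forces $d:=\dim\mathfrak g_2\le\dim\mathfrak g_1$. Apply Lemma 2.1 and (2.5) with $\Phi=\|y\|^d$, $\gamma=C\|\mu\|^{-d}$ and $\theta\uparrow1$. We get $\varsigma\le(Q-d)/2=n/2$.

The model filiform algebra has non-zero brackets $[X_1,X_l]=X_{l+1}$ for $2\le l<n$. Its weights are $\upsilon_1=1$ and $\upsilon_l=l-1$ for $l\ge2$. In exponential coordinates $V_Y$ is the directional derivative along $[x,Y]$, so
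$$
x_1x_{n-1}\partial_n=-\sum_{l=1}^{n-2}x_lV_{X_l}.
$$
The coefficient on the left has degree $n-1$. For $n\ge4$, those on the right have degree at most $n-3$. Hence $y_1y_{n-1}\mu=\mathcal O(R^{-2})$. Lemma 2.1 with $\Phi=y_1y_{n-1}$, $\gamma=|\mu|^{-1}$ and $\theta\uparrow1$ gives $\varsigma\le(Q-2)/2$.

## 3. Lower bounds for $\varsigma$

We use the following facts from Kirillov theory [CG, §§4.3, 4.6].

- An $\operatorname{Ad}^*$-invariant Borel function $\phi$ on $\mathfrak g^*$ defines a scalar symbol, and hence a bi-invariant operator $\phi(D)$ on $L^2(G)$.
- For an invariant Borel set $E$, we have $1_E(D)=0$ if and only if $E$ is Lebesgue null.
- For an invariant polynomial $P$, we have $P(D)=\beta(P)$ on smooth vectors. Here $\beta$ is the symmetrisation map, normalised to send the polynomial $\xi(Y)^k$ to $(-iY)^k$.

Let $P=(P_1,\dots,P_r)$ be real invariant polynomials whose differentials are generically independent. Suppose that $P_c$ depends only on the coordinates $\xi_l$ with $\upsilon_l\ge j_c$, where $j_c$ is a positive integer. Put
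$$
v_c(\xi)=\sum_{\upsilon_l=j_c}\partial_lP_c(\xi)X_l,\qquad v(t,\xi)=\sum_ct_cv_c(\xi),\qquad Q_0=\sum_cj_c.
$$
Each $v_c$ is constant on coadjoint orbits, because $G$ acts trivially on $\mathfrak g_{\ge j}/\mathfrak g_{>j}$.

Every minor of the matrix $\operatorname{Ad}_x-I$ is a homogeneous polynomial in $x$. We allow the empty minor $1$.

**Proposition 3.1.** *Let $\Theta$ be a minor of $\operatorname{Ad}_x-I$ of degree $d$. If $\Theta(y_0)\ne0$ for some $y_0=v(t_0,\xi_0)$, then $\varsigma\ge(Q_0+d)/2$.*

*Proof.* **Step 1: a pointwise bound.** We claim that for $f,g\in C_c^\infty(G)$ and $h\in L^2$,
$$
|f*h*g(x)|\le C_{f,g}|\Theta(x)|^{-1/2}\|h\|_2.\tag{3.1}
$$
Put $\check f(x)=f(x^{-1})$ and $g^x=\delta_x*\check g*\delta_{x^{-1}}$. By Cauchy–Schwarz the left side is at most $\|h\|_2\|\check f*g^x\|_2$. Moreover
$$
\|\check f*g^x\|_2^2=\langle\check f^{\,*}*\check f,\ g^x*(g^x)^*\rangle\lesssim|U\cap\operatorname{Ad}_xU|
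$$
for a fixed Euclidean ball $U$ centred at $0$.

Since $\det\operatorname{Ad}_x=1$, the last volume is at most $|\{y\in U:(\operatorname{Ad}_x-I)y\in2U\}|$. Fix the coordinates of $y$ outside the columns of the minor and change variables in the others. This bounds the volume by $C/|\Theta(x)|$ and proves (3.1).

**Step 2: the test function.** Choose $\varphi\in C_c^\infty(G)$ with $0\le\varphi\le1$ and $\varphi(0)=1$. Put $\varphi_\tau(x)=\varphi(x\exp(-\tau y_0))$. Take the support of $\varphi$ so small that $\Theta\ne0$ on $\operatorname{supp}\varphi_1$.

For a small $\varepsilon>0$, put
$$
I=\{t:\|t-t_0\|\le\varepsilon\},\qquad E=\{\xi:\|v_c(\xi)-v_c(\xi_0)\|<\varepsilon\text{ for all }c\}.
$$
The set $E$ is open, invariant and non-empty. Choose $h_0\in\mathcal S$ with $1_E(D)h_0\ne0$.

The map $P$ is a submersion almost everywhere. So the spectral measure of $1_E(D)h_0$ for the commuting family $P(D)$ is absolutely continuous on $\mathbb R^r$. Choose a compact set $\Sigma$ of positive spectral measure on which the density is bounded, and put $h=1_\Sigma(P(D))1_E(D)h_0$. Then $h\neq0$ and
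$$
\|m(P(D))h\|_2\lesssim\|m\|_{L^2(\mathbb R^r)},\qquad\|m(P(D))h\|_{\rm op}\lesssim\sup_\Sigma|m|.\tag{3.2}
$$
Choose $f,g\in C_c^\infty$ such that $F=f*h*g$ has $\|F\|_2=1$. Note that $m(P(D))F=f*(m(P(D))h)*g$.

**Step 3: transport of mass.** This is an Egorov-type argument. For $t\in I$ put
$$H_t=\sum_ct_cR^{j_c}P_c(D),\qquad F_\tau=e^{-i\tau H_t}F,\qquad\varphi_\tau^R=\varphi_\tau\circ D_{1/R}.$$
The $L^2$ norms of the left-invariant derivatives of $F_\tau$ are finite and independent of $\tau,t,R$. Leibniz's rule reads
$$
\beta(P_c)(\varphi^R_\tau F_\tau)=\sum_\alpha\frac1{\alpha!}\big(\beta(\xi^\alpha)\varphi^R_\tau\big)\,\beta(\partial^\alpha P_c)F_\tau,
$$
and $\beta(\xi^\alpha)\varphi_\tau^R=O(R^{-[\alpha]})$ uniformly.

A non-zero term with $\alpha\ne0$ has $[\alpha]\ge j_c$. Equality holds only for single derivatives of weight $j_c$. Also $\partial_\tau\varphi_\tau=-\sum_l(y_0)_lX_l\varphi_\tau$. Hence, for $0\le\tau\le1$,
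$$
\frac d{d\tau}\langle\varphi_\tau^RF_\tau,F_\tau\rangle=\sum_l\Big\langle(X_l\varphi_\tau)^R\,\big(v(t,D)-y_0\big)_lF_\tau,\ F_\tau\Big\rangle+O(R^{-1}).
$$
Since $F_\tau=1_E(D)F_\tau$, the sum has modulus at most $C\varepsilon$, with $C$ independent of $\varepsilon$ and $F$. Fix $\varepsilon$ so that $C\varepsilon\le1/4$.

As $R\to\infty$ we have $\langle\varphi_0^RF,F\rangle\to1$. Therefore, for large $R$ and all $t\in I$,
$$
\int_{\Omega_R}|e^{-iH_t}F|^2\ge\tfrac12,\qquad\text{where }\Omega_R=D_R(\operatorname{supp}\varphi_1).\tag{3.3}
$$

**Step 4: the square function.** Put $\rho(x)=\int_I|e^{-iH_t}F(x)|^2dt$. For $\phi\in L^2(I)$,
$$
\int_I\phi(t)e^{-iH_t}F\,dt=m(P(D))F,\qquad m(\lambda)=\widehat\phi(R^{j_1}\lambda_1,\dots,R^{j_r}\lambda_r),
$$
and $\|m\|_2=CR^{-Q_0/2}\|\phi\|_2$. By (3.1), (3.2) and duality in $\phi$, we have $\rho\lesssim R^{-Q_0-d}$ on $\Omega_R$. Together with (3.3), this gives
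$$
\int_{\Omega_R}\rho^{1/2}\gtrsim R^{(Q_0+d)/2}.
$$

Now suppose that (1.1) holds with exponent $a$. By (3.2), the map $m\mapsto m(P(D))F$ from $C(\Sigma)$ to $L^1(\Omega_R)$ has norm $\lesssim R^a$. Apply the second inequality in (1.2) to Riemann sums for $\rho$, and use Fatou's lemma. This gives $\int_{\Omega_R}\rho^{1/2}\lesssim R^a$. Hence $a\ge(Q_0+d)/2$. $\square$

Taking one central coordinate for $P$ and $\Theta=1$ shows that $\varsigma\ge1/2$ on every $G$.

**The Cartan group.** The non-zero brackets are $[X_1,X_2]=X_3$, $[X_1,X_3]=X_4$ and $[X_2,X_3]=X_5$, and $Q=10$. Take the invariants
$$\xi_4,\qquad\xi_5,\qquad\xi_1\xi_5-\xi_2\xi_4+\xi_3^2/2,$$
with $j_c=3,3,1$. Then $v_3=\xi_5X_1-\xi_4X_2$. The $X_4$-coordinate of $(\operatorname{Ad}_x-I)X_2$ is $x_1^2/2$. Hence $\varsigma\ge(7+2)/2=(Q-1)/2$.

**Filiform groups.** Take $\xi_n$, with $j=n-1$. For $2\le l\le n-2$ take also
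$$
P_l=\xi_n^{\,n-l}\sum_{k=0}^{n-l}\frac{(-\xi_{n-1}/\xi_n)^k}{k!}\,\xi_{l+k},\qquad j=l-1.
$$
These polynomials are invariant. Indeed, $G$ acts on $(\xi_2,\dots,\xi_n)$ through the flow $\xi_l\mapsto\sum_k t^k\xi_{l+k}/k!$, and we have evaluated this flow at the time when the coordinate $\xi_{n-1}$ vanishes.

For $\xi_n\ne0$, the vectors $v_c$ span the same space as the $X_l$ with $l\ne1,n-1$. Thus $Q_0=Q-n+1$. On that span, the $X_{n-1}$-coordinate of $(\operatorname{Ad}_x-I)X_1$ is $-x_{n-2}$, which has degree $n-3$. Hence $\varsigma\ge(Q-2)/2$.

**Groups satisfying (E1) and (E2).** The restriction $J_\mu|_{\mathfrak v_j}$ depends only on the weight-$2j$ part of $\mu$. By Cramer's rule there are polynomial maps $\omega$ of that part whose values generically form a basis of $\ker J_\mu\cap\mathfrak v_j$.

Take as invariants the central coordinates and the functions $\xi(\omega(\mu))$, for all $j$. For generic $\xi$, the $v_c(\xi)$ then form a homogeneous basis of $\mathfrak g(\xi)$.

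Consider the vector bundle $\{(\xi,x):\xi\text{ regular},\ x\in\mathfrak g(\xi)\}$. By (E2) and Sard's theorem, its projection to $\mathfrak g$ is a submersion at some point $(\xi_0,y_0)$. This is an open condition, so we may take $\xi_0$ generic.

Differentiating the equations $\xi([x,Y])=0$ shows that for every $\dot x\in\mathfrak g$ there is $\dot\xi$ with
$$
\dot\xi([y_0,Y])+\xi_0([\dot x,Y])=0\qquad\text{for all }Y\in\mathfrak g.
$$
Consequently $\ker\operatorname{ad}y_0\subset\mathfrak g(\xi_0)$.

Choose basis vectors $X_l$, $l\in\mathcal J$, spanning a complement of $\mathfrak g(\xi_0)$. Then $\operatorname{Ad}_x-I=\operatorname{ad}x$ has a minor with columns $\mathcal J$ that is non-zero at $y_0$. By (E1), column $l$ is linear in $x_{(\upsilon_l)}$. So this minor has degree $\sum_{l\in\mathcal J}\upsilon_l=Q-Q_0$.

Proposition 3.1 gives $\varsigma\ge Q/2$, which completes the proof of Theorem B(2).

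In odd dimension every line is the radical of a skew form of maximal rank. So free two-step groups on an odd number of generators satisfy (E1) and (E2). This proves Theorem B(3), except for the Métivier lower bound, which is given at the end of §5.

## 4. Proof of Theorem A

Put $\mathcal N(b)=\|(1+|x|)b\|_1+\sum_l(\|X_lb\|_1+\|\tilde X_lb\|_1)$.

**Lemma 4.1.** *Let $0<\alpha\le\alpha'$ and $\Lambda\ge1$. Let $b_j$ be Schwartz functions, indexed by a finite set of integers, such that*
$$
\int b_j=0,\qquad\|b_j\|_{\rm op}\le\alpha,\qquad\|b_j\|_1\le\alpha',\qquad\mathcal N(b_j)\le2^\Lambda\alpha.
$$
*Put $S_jh=h*(b_j)_{2^{-j}}$ and $S=\sum S_j$. Then $\|S\|_{2\to2}\lesssim\Lambda\alpha$. Both $S$ and $S^*$ have weak type $(1,1)$ norm $\lesssim\Lambda\alpha'$.*

*Proof.* Left or right translation by $y$ changes $b_j$ by $O(2^\Lambda\alpha|y|)$ in $L^1$. For $|y|\le1$ this is the $L^1$ mean value inequality [FR, Lemma 2.4], and for $|y|>1$ it is trivial. Since $\int b_j=0$, it follows that
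$$
\|S_i^*S_j\|+\|S_iS_j^*\|\lesssim\alpha^2\min(1,2^{2\Lambda-|i-j|}).
$$
The Cotlar–Stein lemma gives the $L^2$ bound.

Let $K$ be the kernel of $S_j$ or of $S_j^*$. Then
$$
\int_{|x|>C|y|}|K(y^{-1}x)-K(x)|\,dx\lesssim\min\big(\alpha',\ 2^\Lambda\alpha\,2^j|y|,\ 2^\Lambda\alpha\,(2^j|y|)^{-1}\big).
$$
The sum over $j$ is $O(\Lambda\alpha')$. The Calderón–Zygmund theorem [CW, Ch. III] completes the proof. $\square$

### Parts 1 and 3

Let $a>\varsigma+(Q-2\varsigma)/q$. Interpolate between (1.1) and the trivial bound $\|f*u*g\|_{L^1(B_R)}\lesssim R^{Q/2}\|u\|_2$. This gives
$$\|f*u*g\|_{L^1(B_R)}\lesssim R^a\|u\|_{(q)}.$$
Interpolation also gives
$$\|f*u*g\|_2\le(\|f\|_1+\|f\|_2)\|u\|_{(q)}\|g\|_1.$$

Suppose that $u$ is supported in $B_{2^{k+1}}$. On an annulus $|x|\sim\rho\ge C2^k$,
$$
f*u*g=f'*u*g+(f-f')*u*g',
$$
where $f'$ and $g'$ are the restrictions of $f$ and $g$ to $\{|x|>c\rho\}$. The $L^1$ norm on this annulus is therefore $O(\rho^{-N}\|u\|_{(q)})$ for every $N$. It follows that
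$$
\|f*u*g\|_1\lesssim2^{ka}\|u\|_{(q)},\qquad\mathcal N(f*u*g)\lesssim2^{k(a+1)}\|u\|_{(q)}.\tag{4.1}
$$

Write $T=T_\sigma$, $\chi_j=\chi(2^{-j\nu}\mathcal R)$ and $\eta_j=\chi_j-\chi_{j-1}$. We use a decomposition in which every term is smoothed on both sides:
$$
\chi_JT\chi_J-\chi_{-J}T\chi_{-J}=\sum_{-J<j\le J}\big(\chi_jT\eta_j+\eta_jT\chi_{j-1}\big).
$$
The left side tends strongly to $T$ on $L^2$, so it suffices to prove bounds uniform in $J$.

The kernel of $\chi_jT\eta_j$ is the $2^{-j}$-dilate of
$$
K_\eta*\kappa_{2^j}*K_\chi=\sum_{k\ge0}b_{jk},\qquad b_{jk}=K_\zeta*u_{jk}*K_\chi,\qquad u_{jk}=\psi_k\,(K_\eta*\kappa_{2^j}).
$$
The series converges in $L^2$. Each $b_{jk}$ is Schwartz, and it has integral zero because $K_\zeta$ does.

Normalise $\|\sigma\|_{s,q}=1$, so that $\|u_{jk}\|_{(q)}\le2^{-ks}$. For fixed $k$, (4.1) allows us to apply Lemma 4.1 with $\alpha=\alpha'=C2^{k(a-s)}$ and $\Lambda=C(k+1)$. Choose $a<s$. The resulting bounds decay geometrically in $k$, so they can be summed both in $L^2$ and in $L^{1,\infty}$.

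The terms $\eta_jT\chi_{j-1}$ are treated in the same way, with
$$b_{jk}=K_{\chi(2^\nu\cdot)}*\big(\psi_k\,(\kappa_{2^j}*K_\eta)\big)*K_\zeta.$$
Interpolation and duality prove part 1.

If $q=\infty$, we may instead take $\alpha=C2^{-ks}$, keeping $\alpha'$ and $\Lambda$. By Marcinkiewicz interpolation and duality, the $k$-th operator then has $L^p$ norm $\lesssim(k+1)2^{k(2a|1/p-1/2|-s)}$. Taking $a$ close to $\varsigma$ proves part 3.

### Part 2

Use $T=\sum_jT\eta_j$ and $b_{jk}=K_\zeta*u_{jk}$. By Cauchy–Schwarz,
$$\|u_{jk}\|_1\lesssim2^{k(Q/2-s)}\|\sigma\|^{\rm r}_{s,2}.$$
Each $X_l$ is a combination of right-invariant fields with polynomial coefficients. Hence $\mathcal N(b_{jk})\lesssim2^{Ck}\|u_{jk}\|_1$. Lemma 4.1 applies with $\Lambda=C(k+1)$, and we sum in $k$ as before. The left condition is treated symmetrically.

### Part 4

For $\vartheta\in C_c^\infty(G)$ and all $r>0$,
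$$
\|(\vartheta\circ D_r)\,u\|_{\rm op}\le C_\vartheta\|u\|_{\rm op}.\tag{4.2}
$$
Indeed, $\vartheta$ belongs to the Fourier algebra. That algebra acts by multiplication on the bounded convolutors [E], and its norm is invariant under automorphisms.

All moments of $K_\eta$ vanish, since $K_\eta=\mathcal R^mK_{\lambda^{-m}\eta}$ for every $m$. The same is then true of $h=x^\gamma K_\eta$ for every multi-index $\gamma$. By Taylor's formula, $\|h*(K_\eta)_r\|_1$ decays faster than any power of $r$ as $r\to\infty$. A dyadic spectral decomposition now shows that $\pi(\mathcal R)^{-t}\widehat h\in L^\infty(\widehat G)$ for all $t\ge0$.

Condition (M$_N$) is dilation invariant. Combining it with the preceding fact and the Leibniz rule for $\Delta^\alpha$ [FR, §2.4] gives
$$
\sup_r\|x^\alpha(K_\eta*\kappa_r)\|_{\rm op}<\infty\qquad([\alpha]\le N).
$$
The same holds for $\kappa_r*K_\eta$.

Since $\psi_1$ vanishes near $0$, we can write $\psi_1=\sum_l\vartheta_l\,x_l^{\lfloor N/\upsilon_l\rfloor}$ with $\vartheta_l\in C_c^\infty$. Dilate this identity and use (4.2). We obtain $\|\sigma\|_{s,\infty}<\infty$ for $s=\min_l\upsilon_l\lfloor N/\upsilon_l\rfloor$, and part 1 applies.

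### Part 5

Suppose that every bounded symbol with $\|\sigma\|_{s,\infty}<\infty$ is an $L^p$ multiplier. The closed graph theorem gives
$$
\|T_\sigma\|_{p\to p}\lesssim\|\sigma\|_{L^\infty(\widehat G)}+\|\sigma\|_{s,\infty}.\tag{4.3}
$$
Let $f,g\in\mathcal S$ and $\|u\|_{\rm op}\le1$. Put $\kappa^0=(\psi_0\circ D_{1/R})(f*u*g)$.

Fix $m$ so large that the kernel $b$ of $(1+\mathcal R)^{-m}$ lies in $L^1\cap L^2$ [FR2, §4.3]. Write $\tilde{\mathcal R}h=(\mathcal R\delta_0)*h$, and put $\kappa=(1+\tilde{\mathcal R})^m\kappa^0$. Then $b*\kappa=\kappa^0$, and $\kappa$ is supported in $B_{2R}$. By (4.2), $\|A\kappa\|_{\rm op}\le C_A$ for every product $A$ of left- and right-invariant fields.

We claim that $\|\widehat\kappa\|_{s,\infty}\lesssim R^s$. Fix an integer $m'\ge s/\nu$. For $r\ge1$ use the identity
$$
K_\eta*\kappa_r=r^{-m'\nu}K_{\lambda^{-m'}\eta}*(\tilde{\mathcal R}^{m'}\kappa)_r.
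$$
Thus, for every $r>0$, we can write $K_\eta*\kappa_r=K*v$. Here $K$ is one of two fixed Schwartz functions, $v$ is supported in $B_\rho$ with $\rho=2R\max(1,r)$, and $\|v\|_{\rm op}\lesssim\max(1,r)^{-s}$.

If $2^k\le C\rho$, then (4.2) gives $2^{ks}\|\psi_k(K*v)\|_{\rm op}\lesssim R^s$. If $2^k>C\rho$, only the part of $K$ outside $B_{c2^k}$ contributes, and that part has $L^1$ norm $O(2^{-ks})$. The left norm is treated symmetrically. This proves the claim.

Now Hölder's inequality and (4.3) give
$$
\|f*u*g\|_{L^1(B_R)}\lesssim R^{Q/p'}\|b*\kappa\|_p\lesssim R^{s+Q/p'}.
$$
Hence $\varsigma\le s+Q/p'$, contrary to the hypothesis.

For the same $\kappa$, the norms in (M$_N$) are bounded by $\|(1+\mathcal R)^N(x^\alpha\kappa)\|_{\rm op}$ and $\|(1+\tilde{\mathcal R})^N(x^\alpha\kappa)\|_{\rm op}$. These are $O(R^N)$ by (4.2). The same argument therefore proves the assertion about (M$_N$). $\square$

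## 5. Proof of Theorem C

Fix $a$ with $\varsigma<a<s$. Choose a real $\zeta_1\in C_c^\infty(0,\infty)$ that equals $1$ on $t^{-1}\operatorname{supp}\zeta$ for all $1\le t\le2$.

**A local estimate.** We claim that, for continuous $\phi$ supported in $\operatorname{supp}\zeta$,
$$
\|K_\phi\|_{L^1(B_R)}\lesssim R^a\|\phi\|_{L^2(\mathbb R)}.\tag{5.1}
$$
By (1.1), the map $m\mapsto K_{\zeta_1}*K_m*K_{\zeta_1}$ from $C(\operatorname{supp}\zeta_1)$ to $L^1(B_{2R})$ has norm $\lesssim R^a$. Let $\omega$ be the probability measure given by (1.2).

Take $m=\phi(t\,\cdot)$ with $1\le t\le2$. Its kernel is $(K_\phi)_{t^{1/\nu}}$, so
$$
\|K_\phi\|_{L^1(B_R)}^2\lesssim R^{2a}\int|\phi(t\lambda)|^2\,d\omega(\lambda).
$$
Integration in $t$ proves (5.1). Averaging over spectral dilations is also used in [HY].

**A tail estimate.** This part is standard. Let $S=(\lambda\zeta_1)(\mathcal R)$, a self-adjoint convolution operator with Schwartz kernel. Put $E_t=K_{e^{it\lambda}\zeta}=e^{itS}K_\zeta$.

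By the Leibniz rule, the commutator of $S$ with multiplication by $x^\alpha$ has the form $\sum_{[\gamma]<[\alpha]}S_\gamma x^\gamma$, with each $S_\gamma$ bounded on $L^2$. Duhamel's formula and induction give $\|x^\alpha E_t\|_2\lesssim(1+|t|)^{[\alpha]}$. Hence, if $N$ is a common multiple of the weights,
$$
\|(1+|x|)^NE_t\|_2\lesssim(1+|t|)^N.\tag{5.2}
$$

**Summation.** Normalise $F$ so that $F_j=\eta F(2^{j\nu}\cdot)$ satisfies $\|F_j\|_{H^s}\le1$ for all $j$. By homogeneity, Lebesgue null sets have spectral measure zero. Since $s>\varsigma\ge1/2$, we may assume that $F$ is continuous on $(0,\infty)$.

Define $F_{jk}$ by restricting $\widehat{F_j}$ to $\{2^k\le1+|t|<2^{k+1}\}$. Then $\|F_{jk}\|_2\lesssim2^{-ks}$, and $F_j=\sum_k\zeta F_{jk}$ uniformly.

The kernels $b_{jk}=K_{\zeta F_{jk}}$ are Schwartz and have integral zero. By Fourier inversion and (5.2),
$$
\|(1+|x|)^Nb_{jk}\|_2\lesssim2^{k(N+1/2-s)}.
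$$
Choose $\varepsilon>0$ with $a(1+\varepsilon)<s$, and put $R=2^{1+k(1+\varepsilon)}$. For large $N$, Cauchy–Schwarz gives
$$
\int_{|x|>R}(1+|x|)|b_{jk}|\lesssim R^{1+Q/2-N}2^{k(N+1/2-s)}\lesssim2^{-ks}.
$$
Together with (5.1), this gives
$$\|b_{jk}\|_1\le\alpha_k:=C2^{k(a(1+\varepsilon)-s)}.$$
Since $b_{jk}=K_{\zeta_1}*b_{jk}*K_{\zeta_1}$, we also have $\mathcal N(b_{jk})\lesssim R\alpha_k$.

Apply Lemma 4.1 with $\alpha=\alpha'=\alpha_k$ and $\Lambda=C(k+1)$, and sum in $k$. This bounds the partial sums of $F(\mathcal R)=\sum_jF_j(2^{-j\nu}\mathcal R)$ uniformly, and proves Theorem C. $\square$

Finally, Martini and Müller [MM] show that, for a sub-Laplacian on a two-step group, the weak type $(1,1)$ estimate of Theorem C fails when $s<n/2$. Hence $\varsigma\ge n/2$ on Métivier groups. This completes the proof of Theorem B. $\square$
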